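\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\bS}{\mathbb S}
\newcommand{\bV}{\mathbb V}
\newcommand{\bB}{\mathbf B}
\newcommand{\bX}{\mathbf X}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
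\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Vect}{Vect}

\title[Knot homologies for unrolled quantum groups]{Categorified Verma modules and knot homologies for unrolled quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simply-laced simple Lie algebra and every odd $r\ge3$, we construct a finite-dimensional multigraded knot homology. It categorifies the multivariable non-semisimple invariant given by the typical modules of the unrolled quantum group at $q=e^{\pi i/r}$. Like the fully blocked version of grid homology, it is defined up to tensoring with a fixed explicit space. The construction uses KLRW algebras with Verma strands, their braid group action, and matrix factorizations of a power sum of the dots.
\end{abstract}

\maketitle

\section{Introduction}

The search for link homologies has driven the categorification of quantum groups from the start. For finite-dimensional modules at generic $q$, this program has reached its goal. Khovanov--Lauda \cite{KL} and Rouquier \cite{Ro} categorified half of the quantum group by means of the KLR algebras. Webster \cite{We} added red strands to their diagrams and categorified tensor products, braidings and duality maps. This gave a homology for each Reshetikhin--Turaev invariant of a simple Lie algebra.

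Much less is known when the highest weight is a continuous parameter. Naisse--Vaz \cite{NV} categorified Verma modules. For $\mathfrak{sl}_2$, tensor products involving them were categorified by Lacabanne--Naisse--Vaz \cite{LNV} and by Dupont--Naisse \cite{DN}, who represent the Verma factors by blue strands. The paper \cite{DN} announces a braid group action, and Guicardi \cite{Gu} has recently constructed braiding functors for its algebras, for the generators $\sigma_i$ with $i>1$. To pass from braids to knots one also needs cups and caps, for which \cite{Gu} makes a proposal. The difficulty is visible before categorification, since Verma modules are not dualizable.

At a root of unity, a generic Verma module has a finite-dimensional quotient, called a typical module. Typical modules give the non-semisimple knot invariants. These are the ADO polynomials \cite{ADO,CGP} for $\mathfrak{sl}_2$, and polynomials in $\operatorname{rank}\g$ variables in general \cite{GP,Ha,Ru}. The simplest one is the Alexander polynomial, which is categorified by knot Floer homology \cite{OS,Ras}. The theory of $p$-dg algebras has produced categorifications of half of small quantum $\mathfrak{sl}_2$ \cite{KQ}, of its baby Verma modules \cite{RV}, and of colored Jones polynomials at prime roots of unity \cite{QRSW}. We know of no earlier homology theory for the non-semisimple invariants in higher rank.

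\subsection{Content of the paper}
We construct such a theory in all simply-laced types. Let $\g$ have positive roots $\Phi^+$ and root lattice $Q$. Let $r\ge3$ be odd, and put $M=r-1$ and $\zeta=e^{\pi i/r}$. Let $J(K;x)$ be the invariant of a knot $K$ colored by a typical module (Section~\ref{sec:quantum}). For a $\Z\times\frac12Q$-graded vector space $H$, write $P(H)=\sum\dim H^{d,\mu}\,q^dx^\mu$. Let $\bV$ be the graded space with
\[
P(\bV)=\prod_{\beta\in\Phi^+}\ \sum_{k=0}^{M}\qbin{M}{k}_q\,x^{(M/2-k)\beta},
\]
where the $q$-binomials are symmetric under $q\mapsto q^{-1}$. They all equal $1$ at $q=\zeta$, so $P(\bV)$ does not vanish there.

\begin{thm}\label{thm:main}
A presentation of an oriented knot $K$ with $m+1$ bridges determines a complex with finite-dimensional $\Z\times\frac12Q$-graded homology $H^{(m)}(K)$, such that:
\begin{enumerate}
\item $H^{(m)}(K)$ depends only on $K$ and $m$, and $H^{(m+1)}(K)\cong H^{(m)}(K)\otimes\bV$. Hence $\mathcal P(K)=P(H^{(m)}(K))/P(\bV)^m$ is a knot invariant.
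\item $\mathcal P(K)|_{q=\zeta}=J(K;x)$.
\item $\mathcal P(K\#K')=\mathcal P(K)\mathcal P(K')$.
\end{enumerate}
\end{thm}

The differential has degree $r$, so evaluation at $q=\zeta$ is the Euler characteristic of the complex. The factor $\bV$ plays the same role as the two-dimensional factor in fully blocked grid homology \cite{MOS}. We do not prove that it can be split off, that is, that $\mathcal P(K)$ is a polynomial with nonnegative coefficients.

\subsubsection{Blue strands and a potential}
We use KLRW algebras in which all colored strands are blue. Their braiding bimodules are modelled on those of \cite{We,Gu}, and we give a short proof of the braid group action in Section~\ref{sec:braid}. To specialize $q$, we pass to matrix factorizations of the central element $W=\sum x_p^r$. This potential comes from Khovanov--Rozansky homology \cite{KR} and its colored version \cite{Wu}. It annihilates every PBW stratum of a KLR algebra in which some root occurs $r$ times. What remains has a top weight, and the category in that weight has a single generator $\Theta$.

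\subsubsection{The oval}
A cup is categorified by an object that we call the oval. One should picture a closed curve around two punctures, carrying $\Theta$. The picture comes from the homological models of Bigelow \cite{Big} and Ito \cite{It} and from Beliakova's oval diagrams \cite{Be}. We define the oval as a deformation of the standard object generated by $\Theta$.

Its existence, and the invariance of the homology, rest on Proposition~\ref{prop:end}. This identifies the endomorphisms of the standard object with the Hochschild homology of the KLR factorization categories. It is a categorical form of Radford's formula for traces in a finite-dimensional Hopf algebra \cite{Ra}. The PBW stratification then bounds the degrees of these endomorphisms, and the bound shows that there is exactly one deformation parameter for each simple root.

\section{The unrolled quantum group and its knot invariant}\label{sec:quantum}

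Let $\alpha_i$, $i\in I$, be the simple roots, with $(\alpha_i,\alpha_i)=2$, and let $Q^+$ be the monoid they generate. Put $\zeta^z=e^{\pi iz/r}$ and
\[
\gamma=M\sum_{\beta\in\Phi^+}\beta=2M\rho,\qquad\text{so that}\qquad(\gamma,\mu)=2M\hgt\mu .
\]

The unrolled quantum group has generators $E_i,F_i,K_i^{\pm1},H_i$, the usual relations at $q=\zeta$, and vanishing $r$-th powers of all root vectors. Its finite-dimensional weight modules form a ribbon category \cite{GP,Ru}. We normalize $F_i$ so that its coproduct is
\begin{equation}\label{eq:coprod}
F_i\otimes K_i+1\otimes F_i .
\end{equation}
We fix the mirror convention as follows. If $u$ has weight $\Lambda$ and $v$ is a highest weight vector of weight $\Lambda'$, then the inverse braiding is given by
\begin{equation}\label{eq:R}
u\otimes v\longmapsto\zeta^{-(\Lambda,\Lambda')}\,v\otimes u .
\end{equation}

The subalgebra $\mathfrak u$ generated by the $F_i$ embeds in Lusztig's divided power form $U^-_\zeta$. It has a PBW basis with exponents between $0$ and $M$. Its top weight space $\mathfrak u_\gamma$ is spanned by one element $F_{\rm top}$, which lies in $F_i^M\mathfrak u$ for every $i$.

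For generic $\lambda$, the \emph{typical module} $V(\lambda)$ is free over $\mathfrak u$ on a highest weight vector $v_\lambda$ of weight $M\rho+\lambda$. It is simple, and $V(\lambda)^*\cong V(-\lambda)$. A long knot with framing zero, colored by $V(\lambda)$, acts by a scalar. This scalar is $J(K;x)$, where $x^\mu=\zeta^{2(\lambda,\mu)}$.

\begin{lem}\label{lem:cup}
The vector $F_{\rm top}(v_\lambda\otimes v_{-\lambda})$ spans the invariants in $V(\lambda)\otimes V(-\lambda)$.
\end{lem}

\begin{proof}
It is nonzero, has weight $0$, and is killed by the $F_i$. Write it as $F_i^Mu$ with $u\in\mathfrak u_{\gamma-M\alpha_i}(v_\lambda\otimes v_{-\lambda})$. Then $E_iu=0$, because $\mathfrak u_{\gamma-(M+1)\alpha_i}=0$. Also $H_iu=2Mu$, so $E_iF_i^Mu=[M][r]F_i^{M-1}u=0$.
\end{proof}

\section{Preliminaries and conventions}

\subsection{Matrix factorizations}\label{ssec:mf}
We work over $\C$. Modules carry a degree in $\Z$, an Alexander degree in $\frac12Q$, and a parity which only governs Koszul signs. We write $q^s$ for a shift of degree. Isomorphisms preserve both degrees, but they may be odd.

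Let $T$ be an even algebra, free of finite rank over a central polynomial ring, and let $W$ be an element of this ring of degree $2r$. A \emph{curved module} is a finitely generated module with an odd endomorphism $d$, of degree $r$ and Alexander degree $0$, such that $d^2=W$. It is a \emph{factorization} if the module is projective.

Maps from a factorization $Y$ to a curved module $Y'$ form a complex $\Hom(Y,Y')$. We denote its homology by $H(Y,Y')$. Factorizations form a dg category $\MF(T)$, whose homotopy category is triangulated and Krull--Schmidt. When we totalize a bounded complex, the term in cohomological degree $j$ is shifted by $q^{rj}$. We put $\chi(C)=P(H(C))|_{q=\zeta}$.

The totalization of a finite exact sequence of complexes is acyclic. This has two standard consequences (see \cite{EP}).
\begin{itemize}
\item If $Y'$ is a curved module of finite projective dimension, then $H(-,Y')$ is represented by a factorization. Short exact sequences of such modules give triangles.
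\item A bounded complex of bimodules, linear over the center and projective as right modules, defines a functor on factorizations. The functor depends only on the class of the complex in the derived category.
\end{itemize}
A complex of bimodules which is perfect as a right module has a representative of this kind, obtained by truncating a projective bimodule resolution. So invertible bimodules induce equivalences of factorization categories.

We also use the usual theory of smooth and proper dg categories \cite{Ke}: duals, Serre functors, traces and Hochschild homology. It applies unchanged when the differential has degree $r$.

\subsection{Twists}
Suppose $T$ has an additional bounded grading, called \emph{weight}, by a free commutative monoid. Let $N$ be a weight-graded factorization whose differential $d$ has weight zero. A \emph{twist} of $N$ is a factorization $(N,d+\delta)$, where $\delta$ is a sum of terms of positive weight. The terms of $\delta$ whose weight has height one are cycles. Their classes in $H^r(N,N)$ form the \emph{linear part} of the twist.

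\begin{lem}\label{lem:twist}
\begin{enumerate}
\item If $Y,Y'$ are twists of $N,N'$, there is a finite spectral sequence from $H(N,N')$ to $H(Y,Y')$.
\item A weight-homogeneous isomorphism $N\cong N'$ in the homotopy category carries each twist of $N$ to a twist of $N'$ with the corresponding linear part.
\item If $H^r(N,N)$ vanishes in weights of height at least two, then twists of $N$ with the same linear part are isomorphic.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), filter by weight. Part (2) is the perturbation lemma, whose series is finite because weights are bounded. For (3), suppose $\delta$ and $\delta'$ agree in heights less than $k$. Their difference in height $k$ is a cycle, hence a boundary $[d,h]$. Conjugating one of them by $1+h$ makes them agree in height $k$ as well.
\end{proof}

\section{Matrix factorizations over KLR algebras}For $\nu\in Q^+$, let $R(\nu)$ be the KLR algebra \cite{KL,Ro}, with the double crossing of two strands with adjacent labels equal to $\pm(x_1-x_2)$. A dot has degree $2$, and a crossing has degree $-(\alpha_i,\alpha_j)$. Put
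\[
W=\sum_px_p^r,\qquad \cM(\nu)=\MF(R(\nu)).
\]
Since $W$ is additive, the induction product $\circ$ and restriction act on factorizations. Reflection in a vertical line, with a sign on crossings of equally labelled strands, is an involution $y\mapsto y^{\rev}$ that reverses $\circ$. Everything in this section holds for tensor products of KLR algebras, with the same proofs.

\subsection{Strata}
We recall the following from \cite{Ka,BKM,KLo}. Fix a convex order on $\Phi^+$. Each root $\beta$ has a cuspidal module $L(\beta)$ and a root module $\Delta(\beta)$, with endomorphism ring $\C[z]$. Each Kostant partition $\pi=(m_\beta)$ of $\nu$ has a standard module $\Delta(\pi)$. It is the ordered induction product of the divided powers $\Delta(\beta)^{(m_\beta)}$, and it is free over
\[
\End\Delta(\pi)=\Lambda_\pi=\bigotimes_\beta\Sym_{m_\beta},
\]
where $\Sym_m$ is the ring of symmetric polynomials in $m$ variables. The standard modules have no higher self-extensions and are semiorthogonal. The algebra $R(\nu)$ has finite global dimension, and a chain of ideals with subquotients $\Delta(\pi)\otimes_{\Lambda_\pi}\Delta(\pi)^{\rm op}$.

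For our parameters, $\Delta(\beta)$ is $L(\beta)[z]$ with $z$ added to every dot. So $W$ acts on $\Delta(\pi)$ as $\sum_\beta\hgt(\beta)\,p_r$, where $p_r\in\Sym_{m_\beta}$ is the power sum.

\begin{lem}\label{lem:strata}
\begin{enumerate}
\item $\cM(\nu)=0$ unless $\nu=\sum m_\beta\beta$ with $0\le m_\beta\le M$. In particular it vanishes for $\nu>\gamma$, and for $\nu=\gamma-k\alpha_i$ with $k>M$.
\item The categories $\cM(\gamma)$, $\cM(\gamma-M\alpha_i)$ and $\cM(M\alpha_i)$ are equivalent to the category $\Vect$ of finite-dimensional graded spaces. Their generators $\Theta,\Theta_i',\Theta_i$ satisfy $\Theta\cong\Theta'_i\circ\Theta_i$.
\item $\cM(\nu)$ is smooth and proper, and its Hochschild homology satisfies
\[
P(\HH(\cM(\nu)))=\sum_\pi\prod_\beta\qbin{M}{m_\beta}_q,
\]
summed over the Kostant partitions of $\nu$ with all $m_\beta\le M$.
\end{enumerate}
\end{lem}

\begin{proof}
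The chain of ideals filters any factorization by curved modules $\Delta(\pi)\otimes_{\Lambda_\pi}Y_\pi$ with $Y_\pi\in\MF(\Lambda_\pi)$. By the facts on extensions, $\cM(\nu)$ therefore has a semiorthogonal decomposition with components $\MF(\Lambda_\pi)$.

In $\Sym_m$ we have $\partial p_r/\partial e_j=\pm r\,h_{r-j}$. If $m\ge r$, the derivative for $j=r$ is a unit, and $\partial d/\partial e_r$ gives a contraction of any factorization. This proves (1).

If $m\le M$, the Jacobian ring is the cohomology of the Grassmannian $\mathrm{Gr}(m,M)$. For $m=M$ it is $\C$, so $p_r$ is a nondegenerate quadratic form in suitable graded coordinates. As $M$ is even, Kn\"orrer periodicity gives $\MF(\Sym_M)\simeq\Vect$. Each weight in (2) has a single Kostant partition with multiplicities at most $M$, and these multiplicities are $0$ or $M$. Choosing a convex order with $\alpha_i$ at the appropriate end gives the last assertion of (2).

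For $m\le M$, the category $\MF(\Sym_m)$ is smooth and proper. Its Hochschild homology is the Jacobian ring times $de_1\cdots de_m$ \cite{Dy}, and this form has degree $\sum_j(2j-r)=-m(M-m)$. Morphism spaces between the components are finitely generated over $\Lambda_\pi$ and killed by the Jacobian ideal, so they are finite-dimensional. Now (3) follows from the additivity of Hochschild homology.
\end{proof}

\subsection{Thin objects}
The module $L(i)=L(\alpha_i)$ corresponds to the factorization $(x,x^{r-1})$ of $\C[x]$. We call the products $L(i_1)\circ\dots\circ L(i_k)$ \emph{thin}.

\begin{lem}\label{lem:thin}
The thin objects generate $\cM(\nu)$ under shifts, cones and direct summands.
\end{lem}

\begin{proof}
Each nonzero $\MF(\Lambda_\pi)$ is generated by the residue field \cite{Dy}, which corresponds to an induction product of cuspidal modules. So it suffices to treat $L(\beta)$, by induction on the height. A minimal pair $\beta=\beta'+\beta''$ gives, up to shifts, an exact sequence \cite[Theorem 4.10]{BKM}
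\[
0\to\Delta(\beta')\circ\Delta(\beta'')\to\Delta(\beta'')\circ\Delta(\beta')\to\Delta(\beta)\to0 .
\]
The polynomial generators $z',z''$ are linear combinations of the central elements given by the sum of the dots with a fixed label. So the sequence is linear over $\C[z',z'']$, and both variables act as $z$ on $\Delta(\beta)$.

Tensor the sequence with the Koszul factorization of $(z',z'')$. The first two terms become $L(\beta')\circ L(\beta'')$ and $L(\beta'')\circ L(\beta')$. The third becomes the cone of a multiple of $z^{r-1}$ acting on $L(\beta)$, which is a sum of two shifts of $L(\beta)$.
\end{proof}

In particular, $\MF(R(\mu)\otimes R(\nu))\simeq\cM(\mu)\otimes\cM(\nu)$.

\subsection{The Serre functor}

\begin{lem}\label{lem:serre}
The Serre functor of $\cM(\nu)$ is $y\mapsto y^{\rev}$, up to a shift.
\end{lem}

\begin{proof}
Write $R=R(\nu)$, and let $Z$ be its center. For factorizations $Y,Y'$ we have
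\[
\Hom_Z(\Hom(Y,Y'),Z)=\Hom(Y',Y\otimes_R\Hom_Z(R,Z)).
\]
The complex $\Hom(Y,Y')$ has finite-dimensional homology, so by local duality the left side is a shift of its linear dual. It remains to identify the bimodule $\Hom_Z(R,Z)$.

The algebra $R$ is free over the subalgebra $D$ generated by dots and idempotents, with basis $\tau_w$, $w\in S_n$. Let $t\colon R\to Z$ take the coefficient of the longest element $\tau_{w_0}$ and apply the Demazure trace $D\to Z$. The form $t(ab)$ is perfect, by triangularity with respect to length.

Choose an orientation of the Dynkin diagram. Over the fraction field of $Z$, the polynomial representation identifies $R$ with $\operatorname{Frac}(D)\rtimes S_n$. There $t(a)=\operatorname{Tr}(gw_0a)$, where $g^{-1}$ is, up to a sign for each word, the product of the $x_p-x_{p'}$ over the pairs $p<p'$ whose labels form an arrow. Conjugation by $gw_0$ reverses words and dots, and sends $\tau_k$ to $\pm\tau_{n-k}$. So the Nakayama automorphism is the reflection, up to conjugation by signs.
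\end{proof}

\section{KLRW algebras with blue strands}

\subsection{Definition and basis}
Fix signs $\epsilon_1,\dots,\epsilon_n$. A \emph{word} is a sequence made of $n$ blue strands, carrying these signs in order, and of black strands labelled by $I$. The blue strands divide it into regions $0,\dots,n$.

\begin{defn}
The objects of the category $\cT$ are words. Its morphisms are spanned by diagrams, read from bottom to top, in which blue strands do not cross each other. The relations are as follows.
\begin{itemize}
\item Black strands satisfy the KLR relations.
\item Dots slide through blue strands, and braid moves involving a blue strand hold without correction.
\item Two successive crossings of a black strand with the same blue strand give zero.
\end{itemize}
A crossing of a black strand labelled $i$ with the blue strand $a$ has degree $M$ and Alexander degree $\epsilon_a\alpha_i/2$.
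\end{defn}

For $\mathfrak{sl}_2$ these are the blue relations of \cite{DN}, except that we allow black strands in region $0$ and use no nails. We identify words with projective right modules, and we keep the potential $W=\sum x_p^r$.

For a permutation $w$, let $B_w(U,V)$ be spanned by the diagrams from $U$ to $V$ in which the blue strands form a reduced expression of $w$, modulo the same relations. Crossings of two blue strands have degree zero. Thus $B_w$ is a bimodule, and $B_1=\Hom$.

\begin{lem}\label{lem:basis}
For each label-preserving matching of the black strands of $U$ and $V$, choose a diagram in which no two strands cross twice. These diagrams form a basis of $B_w(U,V)$ over the polynomial ring of dots on $U$.
\end{lem}

\begin{proof}
As in \cite[Section 5]{DN}, deform the last relation so that the double crossing equals a parameter $\delta$. The deformed diagrams act on the KLR polynomial representation over $\C[\delta]$. A black strand crossing a blue strand from right to left acts by $\delta$, and all other crossings with blue strands act by $1$.

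The argument of \cite[Section 4]{We} now applies. Braid moves and dot slides hold up to diagrams with fewer crossings, so the chosen diagrams span. They act with distinct leading permutations, so they are independent. Finally set $\delta=0$.
\end{proof}

A block of adjacent blue strands, with no black strand between them, therefore behaves as a single blue strand. We use this without comment. We also use two symmetries of the relations: the \emph{mirror}, which is reflection in a vertical line, and the \emph{flip}, which turns diagrams upside down.

For a blue strand $a$, let $\wt_a\in Q^+$ be the sum of the labels of all crossings where a black strand passes $a$ from right to left. These \emph{weights} are bounded gradings on $\cT$ and $B_w$. For a factorization $Y$, let $Y^\to$ be obtained by keeping only the weight zero part of the differential. Then $Y$ is a twist of $Y^\to$.

If we discard all crossings with blue strands, $Y$ splits into \emph{components}. These are factorizations over the algebras $R(\nu_0)\otimes\dots\otimes R(\nu_n)$, where $\nu_k$ is the sum of the labels in region $k$. The object $Y^\to$ is an iterated cone of the components of $Y$. We call a word \emph{thin} when each of its black strands carries the factorization $L(i)$.

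\begin{lem}\label{lem:comp}
A factorization over $\cT$ is contractible if and only if all its components are. The spaces $H(Y,Y')$ are finite-dimensional.
\end{lem}

\begin{proof}
The crossings with blue strands generate a nilpotent ideal, which gives the first claim. For the second, Lemmas \ref{lem:twist} and \ref{lem:thin} reduce us to thin $Y$. Then $H(Y,Y')$ is finitely generated over the dots, which act on it by zero.
\end{proof}

\subsection{Concatenation and restriction}
We write $V_1\cdot V_2$ for horizontal concatenation. Lemma~\ref{lem:basis} gives the Mackey decomposition
\begin{equation}\label{eq:mackey}
B_w(U,V_1\cdot V_2)=\bigoplus B_{w_1}(U_1,V_1)\otimes B_{w_2}(U_2,V_2).
\end{equation}
The sum runs over the ways to split the black strands of $U$ in two subsets. The word $U_k$ consists of the $k$-th subset and of the blue strands ending in $V_k$. A summand is embedded by precomposing with the diagram that sorts the strands.

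The decomposition is natural in $V_1$ and $V_2$. Dots on $U$ preserve the filtration by the number of black crossings in the sorting diagram, and act factorwise on its subquotients. There are similar decompositions for more factors, and flipped ones.

Put $(\sE_i^LY)(U)=Y(i\cdot U)$. This is a module over $\C[x]\otimes\cT$, where $x$ is the dot on the additional strand. The functor $\sE_i^L$ preserves finitely generated projectives and is right adjoint to concatenation on the left. We define $\sE^R_i$ by the mirror, and $\Res^L_\mu$ in the same way with several additional strands of total label $\mu$. All our statements remain true when extra KLR tensor factors, such as this $\C[x]$, are present.

Let $L$ be a factorization or complex on a single black strand labelled $j$. The flip of \eqref{eq:mackey} gives exact sequences, up to shifts,
\begin{equation}\label{eq:ses}
\begin{aligned}
&0\to L\otimes Y\to\sE^L_i(L\cdot Y)\to L\cdot\sE_i^LY\to0,\\
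&0\to(\sE_i^LY)\cdot L\to\sE_i^L(Y\cdot L)\to L\otimes Y\to0,
\end{aligned}
\end{equation}
where the terms $L\otimes Y$ are omitted if $i\ne j$. For $i=j$, the last projection induces, up to a shift, an isomorphism
\begin{equation}\label{eq:coind}
\Hom(Y',Y\cdot L)\cong\Hom(\sE_i^LY',L\otimes Y).
\end{equation}
Indeed, on words both sides are sums over the positions of the strands labelled $i$ in $Y'$, and the map is unitriangular. This is the usual comparison of induction and coinduction \cite{LV}.

\subsection{Closed objects}
We call a factorization or a bounded complex $Y$ \emph{left-closed} if $\sE_i^LY\simeq0$ for all $i$. We call a factorization \emph{left-sided} if its components with empty region $0$ are contractible. Right-closed objects are defined by the mirror. By \eqref{eq:mackey}, a concatenation of left-closed objects is left-closed.

\begin{lem}\label{lem:closed}
For a factorization $Y$, the following are equivalent:
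\begin{enumerate}
\item $Y$ is left-closed;
\item $Y^\to$ is left-closed;
\item $H(Z,Y)=0$ for all left-sided $Z$.
\end{enumerate}
In particular, a factorization which is left-closed and left-sided is contractible.
\end{lem}

\begin{proof}
We have $\sE^L_i(Y^\to)=(\sE_i^LY)^\to$, so (1) and (2) are equivalent by Lemma~\ref{lem:comp}. To deduce (3), Lemmas \ref{lem:twist} and \ref{lem:thin} allow us to replace $Y$ by $Y^\to$, and $Z$ by a thin word with a strand in region $0$. Then we apply adjunction. Conversely, take $Z$ to be the object induced from $\sE_i^LY$. Then (3) says that $\sE_i^LY$ has no nonzero endomorphisms.
\end{proof}

The last argument also shows that $\Res_\mu^LY\simeq0$ for left-closed $Y$ and all $\mu\ne0$.

\begin{lem}\label{lem:sep}
Let $Y_2$ be left-closed, with black labels summing to $\nu$, and let $a$ be its first blue strand. Let $Z$ have a single component, whose labels to the right of $a$ sum to $\nu'$. If $\nu'<\nu$, then $H(Z,Y_1\cdot Y_2)=0$. If $\nu'=\nu$, this homology is computed by the summand of \eqref{eq:mackey} in which exactly the strands to the right of $a$ end in $Y_2$.
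\end{lem}

\begin{proof}
We may assume that $Z$ is thin. In every other subquotient of the Mackey filtration, some strand starts to the left of $a$ and ends in $Y_2$. Such a subquotient is acyclic.
\end{proof}

\subsection{Standard objects}
Let $Y$ be left-closed, and let $L$ be a single black strand labelled $i$. By \eqref{eq:ses}, both $\sE^L_i(L\cdot Y)$ and $\sE_i^L(Y\cdot L)$ are isomorphic to $L\otimes Y$, and the other restrictions vanish. Adjunction gives a natural map $L\cdot Y\to Y\cdot L$ which becomes invertible under every $\sE_j^L$. So
\[
\sF_LY=\operatorname{Cone}(L\cdot Y\to Y\cdot L)
\]
is left-closed.

We say that a left-closed $Y$ is the \emph{closure} of $Z$ if there is a map $Z\to Y$ with left-sided cone. By Lemma~\ref{lem:closed}, the closure corepresents $H(Z,-)$ on left-closed objects, so it is unique. For example, $\sF_LY$ is the closure of $Y\cdot L$.

Let $A$ be a single blue strand. Iterating the functors $\sF_L$ gives a closure $\bS(y)$ of $A\cdot y$ for each thin $y$. By Lemma~\ref{lem:thin}, such a closure exists for all $y\in\cM(\nu)$. All maps used have weight zero, so we can take $\bS(y)=\bS(y)^\to$.

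For a black word $U$, the same construction gives a left-closed bounded complex $\bS_A(U)$. Its terms are $A\cdot U$ and words with a strand in region $0$. These complexes are the counterparts of the derived standard modules of \cite{DN}.

\section{The braid group action}\label{sec:braid}

Let $A$ and $B$ be adjacent blocks of blue strands. Let $w$ be the permutation with order $(B,A)$ at the bottom and $(A,B)$ at the top. For a word $V$ on the block $A$, let $\varphi\in B_w(B\cdot V,V\cdot B)$ be the diagram in which all strands of $V$ cross $B$. It is natural in $V$.

\begin{lem}\label{lem:key}
If $D$ is a left-closed bounded complex or factorization on $A$, then
\[
\varphi\colon\Hom(Z,B\cdot D)\to B_w(Z,D\cdot B)
\]
is a quasi-isomorphism for every bounded complex, respectively factorization, $Z$.
\end{lem}

\begin{proof}
In the first case we may assume that $Z$ is a word. In the second, filtering by weight, we may assume that $D=D^\to$ and that $Z$ has a single component. Let $Z_A$ be obtained from $Z$ by erasing $B$. By \eqref{eq:mackey}, both sides are $\Hom(Z_A,D)$. If no black strand of $Z$ lies to the left of a strand of $B$, then $\varphi$ acts as the identity. Otherwise $Z_A$ has a black strand in region $0$, and both sides are acyclic.
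\end{proof}

\begin{prop}\label{prop:braid}
The bimodules $B_s$, for simple transpositions $s$, are invertible in the derived category and satisfy the braid relations. The resulting functors on factorizations commute with concatenation on either side, and preserve left-closed objects.
\end{prop}

\begin{proof}
Write $\bB_sV=B_s(-,V)$. By \eqref{eq:mackey}, concatenation is exact, and $\bB_s(V_1\cdot V\cdot V_2)=V_1\cdot\bB_sV\cdot V_2$ when the two crossing strands belong to $V$. Let these strands be $a,b$, in this order at the top.

The complexes $V_1\cdot\bS_a(U)\cdot b\cdot V_2$ generate the perfect derived category, by induction on the number of black strands between $a$ and $b$. Lemma~\ref{lem:key} gives
\begin{equation}\label{eq:Bstd}
\bB_s(V_1\cdot\bS_a(U)\cdot b\cdot V_2)\cong V_1\cdot b\cdot\bS_a(U)\cdot V_2,
\end{equation}
shifted by the degree of $\varphi$. So $B_s$ is perfect as a right module.

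Suppose that $s$ is stacked on top of $w$ and that their lengths add. We claim that the composition map $B_s\otimes^LB_w\to B_{sw}$ is a quasi-isomorphism. It suffices to test this on the generators above. There \eqref{eq:mackey}, with three factors, reduces the claim to Lemma~\ref{lem:key}, since $a$ and $b$ do not cross in $w$. This proves the braid relations.

The mirror images $D$ of the complexes $\bS_b(U)$ are right-closed, and the objects $Y=V_1\cdot a\cdot D\cdot V_2$ also generate. By the mirror of Lemma~\ref{lem:key}, $\varphi$ identifies $\bB_sY$ with $Y'=V_1\cdot D\cdot a\cdot V_2$. By the mirror of \eqref{eq:coind}, $\Hom(D,-)$ is acyclic on words with a strand in region $0$. So the flip of Lemma~\ref{lem:key} applies. It shows that precomposition with the same $\varphi$ is a quasi-isomorphism
\[
\Hom(Y,V)\to B_s(Y',V)\simeq\Hom(\bB_sY,\bB_sV).
\]
Thus $\bB_s$ is fully faithful. The flip gives the same conclusions for the other module structure, so $B_s$ is invertible.

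The compatibility with concatenation passes to factorizations by \S\ref{ssec:mf}, and it passes to inverse functors formally. Being equivalences, the functors then also commute with the right adjoints $\sE^L_i$.
\end{proof}

We assign $\bB_{s_k}$ to the braid generator $\sigma_k^{-1}$. When the two strands have the same sign $\epsilon$, we normalize this functor by lowering the degree by $M\hgt\gamma$ and the Alexander degree by $\epsilon\gamma/2$. We write $\bB_\beta$ for the normalized functor of a braid $\beta$.

\section{The oval}

Let $A$ be a block of two blue strands with opposite signs. Black strands of total label $\mu$ cross it in degree $(\mu,\gamma)$ and Alexander degree $0$. Put $N=\bS(\Theta)$. Let $N_\mu\in\cM(\mu)\otimes\cM(\gamma-\mu)$ be its component with label $\mu$ on the left of $A$, so that $N_0\cong\Theta$. Write
\[
\textstyle\int=\Hom(\Theta,-)\colon\cM(\gamma)\xrightarrow{\ \simeq\ }\Vect .
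\]

\subsection{A perfect pairing}

\begin{lem}\label{lem:copair}
There is an isomorphism $(\mathrm{id}\otimes\int)(N_\mu\circ y)\cong y$, natural in $y\in\cM(\mu)$. Here $y$ is multiplied with the second tensor factor. In particular $N_\gamma\cong\Theta$.
\end{lem}

\begin{proof}
Let $L=L(i)$. The object $\sF_LN$ is left-closed. It is also left-sided, because $\Theta\circ L\simeq0$ by Lemma~\ref{lem:strata}. Hence $L\cdot N\cong N\cdot L$. There is no shift, since crossing $A$ and $\Theta$ has degree $(\alpha_i,\gamma)-(\alpha_i,\gamma)=0$. It follows that $y\cdot N\cong N\cdot y$ for thin $y$.

We make this natural. Since $N$ is left-closed, the Mackey filtration identifies both $\Res^L_\mu(y\cdot N)$ and $\Res^L_\mu(N\cdot y)$ naturally with $y\otimes N$. So the counit $\Ind\Res_\mu^LY\to Y$ is invertible for $Y=y\cdot N$. It is therefore invertible for $Y=N\cdot y$ with $y$ thin, and then for all $y$ by Lemma~\ref{lem:thin}. This gives a natural isomorphism $y\cdot N\cong N\cdot y$.

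Taking the components with labels $(\mu,\gamma)$, we get $y\otimes\Theta\cong N_\mu\circ y$.
\end{proof}

\begin{lem}\label{lem:frob}
The pairing $\cM(\gamma-\mu)\otimes\cM(\mu)\to\Vect$ given by $\int z\circ y$ is perfect, with copairing $N_\mu$. There is a natural isomorphism $\int y\circ z\cong\int z\circ y$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:copair} says that the induced functor from $\cM(\mu)$ to the dual of $\cM(\gamma-\mu)$ has a left inverse, given by $N_\mu$. We have $\Theta^{\rev}\cong\Theta$, with no shift because reflection is an involution. So the mirror of the same lemma, for $\gamma-\mu$, says that the transposed functor has a left inverse. Hence the pairing is perfect.

Equivalences commute with Serre functors, so the Serre functor can be moved from one argument of a perfect pairing to the other. By Lemma~\ref{lem:serre} we get, up to shifts,
\[
\textstyle\int y\circ z\cong\int z^{\rev}\circ y^{\rev}\cong\int z\circ(y^{\rev})^{\rev}=\int z\circ y .
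\]
Let $s(\mu)$ be the total shift; we may assume $\cM(\mu)\neq0$. Applying the isomorphism twice gives $s(\gamma-\mu)=-s(\mu)$. Applying the reflection gives $s(\gamma-\mu)=s(\mu)$. So $s(\mu)=0$.
\end{proof}

\subsection{Endomorphisms of the standard object}
The algebra $\cE=H(N,N)$ is graded by the weight $\wt_A\in Q^+$.

\begin{prop}\label{prop:end}
We have $\cE_\mu\cong q^{2M\hgt\mu}\HH(\cM(\mu))$. In particular, $\cE_\mu$ vanishes in degrees less than $r\hgt\mu$. In degree $r\hgt\mu$ it is one-dimensional if $\mu$ is a sum of distinct simple roots, and zero otherwise.
\end{prop}

\begin{proof}
As $N$ is the closure of $A\cdot\Theta$, we have $\cE=H(A\cdot\Theta,N)$. A diagram from $A\cdot\Theta$ to $N_\mu$ has weight $\mu$, and the differential of $N$ has weight zero. By Lemma~\ref{lem:basis},
\begin{equation}\label{eq:Emu}
\textstyle\cE_\mu=H(A\cdot\Theta,N_\mu)=q^{(\mu,\gamma)}\int\Ind N_\mu .
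\end{equation}
By Lemma~\ref{lem:frob}, we may multiply the two tensor factors of $N_\mu$ in the opposite order. Then $\int\Ind N_\mu$ is the pairing applied to its own copairing. This is the trace of the identity functor, that is, $\HH(\cM(\mu))$.

By Lemma~\ref{lem:strata}(3), a Kostant partition $(m_\beta)$ of $\mu$ contributes a single class in its lowest degree. That degree is
\[
\sum_\beta m_\beta\bigl(2M\hgt\beta-M+m_\beta\bigr)=r\hgt\mu+\sum_\beta m_\beta\bigl((M-1)(\hgt\beta-1)+m_\beta-1\bigr).
\]
Since $M>1$, the last sum is nonnegative. It vanishes exactly when all the parts are simple and distinct.
\end{proof}

Let $\delta_i$ span $\cE_{\alpha_i}$ in degree $r$. This class is odd. To see this, orient the Dynkin diagram, and let $g(U)$ count the pairs of black strands of a word whose labels form an arrow from left to right. As $M$ is even, a diagram from $U$ to $V$ has degree $g(U)+g(V)$ modulo $2$. As $r$ is odd, parity therefore agrees with degree modulo $2$ on the endomorphisms of an indecomposable factorization.

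\begin{lem}\label{lem:deltaiso}
Under the mirror of \eqref{eq:coind}, the class $\delta_i\in H(A\cdot\Theta,N_{\alpha_i})$ corresponds to an isomorphism from $\sE_i^R\Theta$ to a shift of $N_{\alpha_i}$.
\end{lem}

\begin{proof}
The pairing identifies $\cM(\alpha_i)\otimes\cM(\gamma-\alpha_i)$ with the endofunctors of $\cM(\alpha_i)$. Under this identification $N_{\alpha_i}$ is the identity. By \eqref{eq:coind} and Lemma~\ref{lem:frob}, the object $\sE_i^R\Theta$ corepresents the trace, up to a shift. So it is a shift of the inverse Serre functor.

For $\cM(\alpha_i)=\MF(\C[x])$, the Serre functor is a shift. Thus $\cE_{\alpha_i}$ is a shift of the Hochschild cohomology $\C[x]/(x^M)$, whose class of lowest degree is the identity.
\end{proof}

\begin{lem}\label{lem:comm}
We have $\delta_i\delta_j+\delta_j\delta_i=0$ in $\cE$ for all $i,j$.
\end{lem}

\begin{proof}
For $i=j$, the space $\cE_{2\alpha_i}$ vanishes in degree $2r$. Suppose $i\ne j$. On left-closed objects, put $\sF=\sF_{L(i)}$, and let $\sE=\Hom_{\C[x]}(L(i),\sE_i^R-)$ be its right adjoint.

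Apply $\sE$ to the cone defining $\sF Y$, and use the mirror of \eqref{eq:ses}. This gives a natural filtration of $\sE\sF Y$. Its subquotients are shifts of $Y$, together with the cone of a map $L(i)\cdot\sE Y\to\sE Y\cdot L(i)$. That cone is left-closed, so it is $\sF\sE Y$. By induction, $\Psi=\sE^M\sF^M$ has a finite natural filtration whose subquotients are shifts of the identity or vanish on objects killed by $\sE$. The weight shifts which occur are multiples of $\alpha_i$.

Let $Z=\bS(\Theta'_i)$ and $\cE'=H(Z,Z)$. We have $\cM(\gamma-k\alpha_i)=0$ for $k>M$. Hence $\sE Z$ is left-sided as well as left-closed, so $\sE Z\simeq0$. For the same reason, the analogue of \eqref{eq:Emu} shows that $\cE'_{k\alpha_i}=0$ for $k>0$, while $\cE'_0=\C$.

So $\Psi Z$ is an iterated extension of shifts of $Z$ in which all connecting maps are scalars. Cancelling them, we get $\Psi Z\cong Z\otimes G$ for a filtered graded space $G$. For $f\in\cE'$, naturality of the filtration gives
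\[
\Psi(f)=f\otimes1+\text{terms which lower the filtration of }G .
\]
By adjunction, $H(\sF^MZ,\sF^MZ)=\cE'\otimes G$. Precomposition with $\sF^M(f)$ is right multiplication by $f$, and postcomposition is $\Psi(f)$.

By Lemma~\ref{lem:strata}(2), $L(i)^{\circ M}\cong G'\otimes\Theta_i$ for some space $G'\ne0$. So $\sF^M\cong G'\otimes\Phi$, where $\Phi Y$ is the closure of $Y\cdot\Theta_i$, and $\Phi Z\cong N$. Thus
\[
\End(G')\otimes\cE\cong\cE'\otimes G .
\]
Comparing the weights $0$ and $\alpha_j$ shows that $\Phi$ maps $\cE'_{\alpha_j}$ isomorphically to $\cE_{\alpha_j}$. Write $\delta_j=\Phi(f)$. In weight $\alpha_i$, the class $\mathrm{id}\otimes\delta_i$ corresponds to $1\otimes g$ for some odd $g\ne0$.

The products $\delta_i\delta_j$ and $\delta_j\delta_i$ now correspond to $-f\otimes g$ and to $f\otimes g$ plus lower terms. They are proportional by Proposition~\ref{prop:end}, so they are opposite.
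\end{proof}

\subsection{Construction of the oval}

\begin{prop}\label{prop:oval}
For each $t\in(\C^\times)^I$ there is a twist $X_t$ of $N$, unique up to isomorphism, with linear part $\sum t_i\delta_i$. It is both left-closed and right-closed.
\end{prop}

\begin{proof}
We construct the twisting term by induction on the height of its weight. The obstruction in weight $\mu$ lies in $\cE_\mu$ and has degree $2r$. It vanishes in height two by Lemma~\ref{lem:comm}, and in greater height by Proposition~\ref{prop:end}. Uniqueness follows from the same proposition and Lemma~\ref{lem:twist}(3).

The twist is left-closed by Lemma~\ref{lem:closed}. Hence $\sE_i^RX_t$ is left-closed too. Its component with empty region $0$ has two parts. The first is $\sE_i^R\Theta$, and has weight $0$. The second is $N_{\alpha_i}$, in which the restricted strand crosses $A$ to reach the strand on the left; it has weight $\alpha_i$.

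For weight reasons, the only differential between these parts goes from the first to the second. It is the map that corresponds to $t_i\delta_i$, which is an isomorphism by Lemma~\ref{lem:deltaiso}. So $\sE_i^RX_t$ is left-sided, and therefore contractible.
\end{proof}

We call $X_t$ an \emph{oval}, and $t$ its \emph{holonomy}. Rescaling the terms of weight $\mu$ by $t^\mu$ turns $X_1$ into $X_t$. We write $X$ for an oval with unspecified holonomy.

\section{Knot homology}

\subsection{The complex of a long plat}
A \emph{long plat} is a braid $\beta$ on $n=2m+1$ strands, closed as follows. For $k\le m$, cups join the starting points $2k-1$ and $2k$, and caps join the corresponding end points. The last starting point and the last end point are left free. We require that the result is a long knot, and we orient it from the free start to the free end. A strand has sign $+1$ if this orientation follows the direction of the braid, and $-1$ otherwise.

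At either end of the braid, let $\bX$ be the concatenation of $m$ ovals and the free blue strand. We define
\[
C(\beta)=q^{-mM\hgt\gamma}\,\Hom(\bX,\bB_\beta\bX).
\]
Its homology is finite-dimensional by Lemma~\ref{lem:comp}.

The complex does not depend on the holonomies. Indeed, rescale it using the weight gradings $\wt_a$, by an element $u_a\in(\C^\times)^I$ for each strand $a$. This multiplies the holonomy of an oval on the strands $a,a'$ by $u_au_{a'}$. The graph whose vertices are the strands and whose edges are the cups and caps is a path. So all holonomies can be changed independently.

\subsection{Moves on cups}

\begin{prop}\label{prop:moves}
The following hold up to a change of holonomies, with no shift of degrees.
\begin{enumerate}
\item The half twist of the two strands of an oval fixes $X$.
\item Passing a blue strand $b$ over or under an oval exchanges $X\cdot b$ and $b\cdot X$.
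\item The braid $s=\sigma_2\sigma_1\sigma_3\sigma_2$ fixes $X\cdot X$.
\item The braid $h=\sigma_2\sigma_1^2\sigma_2$ fixes $X\cdot X$.
\end{enumerate}
\end{prop}

\begin{proof}
If a word has no black strand between two blue strands, then their crossing sends it to the same word, by \eqref{eq:mackey}. This proves (1). Part (2) follows from Lemma~\ref{lem:key} and its mirror, because $X$ is closed on both sides. The degree of $\varphi$ is cancelled by the normalization of $\bB$.

For (3) and (4), call the two blocks $A$ and $B$. We need three observations.

First, let $Y$ be $N$ or $X$, placed on $A$. Then $Y\cdot N$ is the closure of $Y\cdot B\cdot\Theta$. Indeed, any other component of $Y\cdot N$ with empty region $0$ has label greater than $\gamma$ between $A$ and $B$, and is contractible. Likewise $N\cdot N$ is the closure of $A\cdot\Theta\cdot B\cdot\Theta$.

Second, Lemma~\ref{lem:sep} then gives
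\begin{equation}\label{eq:EE}
H(N\cdot N,N\cdot N)\cong\cE\otimes\cE .
\end{equation}

Third, the braid functors are equivalences which preserve left-closed objects. So if a left-closed object corepresents $H(Z,-)$ on left-closed objects, its image corepresents $H(\bB_\beta Z,-)$ there.

We prove (3). By Lemma~\ref{lem:key}, $s^{-1}$ sends $N\cdot B\cdot\Theta$ to $B\cdot N\cdot\Theta$. All components of the latter are contractible except the one coming from $N_\gamma\cong\Theta$. So it is isomorphic to $B\cdot\Theta\cdot A\cdot\Theta$. Passing to closures, we find that $s^{-1}$ fixes $N\cdot N$, compatibly with weights.

By \eqref{eq:EE} and Proposition~\ref{prop:end}, the endomorphisms of $N\cdot N$ of degree $r$ are spanned by the classes $\delta_i\otimes1$ and $1\otimes\delta_i$. They have distinct weights, all of height one. So the equivalence permutes these classes up to nonzero scalars. Now (3) follows from Lemma~\ref{lem:twist}.

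We prove (4). The braid $h$ does not move the fourth strand, and we use the weight $\wt_4$ only. The object $X\cdot N$ is homogeneous for this weight, and $X\cdot X$ is a twist of it. Applying (2) twice shows that $h$ fixes $X\cdot B\cdot\Theta$. Hence it fixes the closure $X\cdot N$.

The spectral sequence starting from \eqref{eq:EE} shows that $H^r(X\cdot N,X\cdot N)$ vanishes in weights of height at least two. In weight $\alpha_i$ it is spanned by the class of $1\otimes\delta_i$. So $h$ multiplies each term of the linear part of $X\cdot X$ by a nonzero scalar, and we conclude by Lemma~\ref{lem:twist}.
\end{proof}

By Proposition~\ref{prop:braid}, these isomorphisms persist after concatenation with other ovals. In particular, by (2), we may allow the free strand of a plat to lie at any position between the cups, or between the caps.

\subsection{Connected sums and stabilization}

\begin{lem}\label{lem:glue}
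Single out a blue strand $a$. Let $Y$ be a factorization on the blue strands before $a$, and $Z$ one on the blue strands up to and including $a$. Let $Y'$ be a factorization on the blue strands after $a$, and $Z'$ one on $a$ and the strands after it. Suppose that $Y'$ is left-closed, and that the black labels of $Y'$ and $Z'$ have the same sum. Then
\[
H(Y\cdot Z',\,Z\cdot Y')\cong H(Y\cdot a,Z)\otimes H(Z',a\cdot Y').
\]
\end{lem}

\begin{proof}
In $\Hom(Y\cdot Z',Z\cdot Y')$, let $\mathcal I$ be spanned by two kinds of diagrams: those with $\wt_a\ne0$, and those starting at a summand of $Z'$ with a black strand to the left of $a$. This is a subcomplex, because a map from a summand without such a strand to a summand with one has $\wt_a\ne0$. Define $\mathcal I'\subset\Hom(Z',a\cdot Y')$ in the same way. Concatenation gives a chain map
\[
\Hom(Y\cdot a,Z)\otimes\bigl(\Hom(Z',a\cdot Y')/\mathcal I'\bigr)\longrightarrow\Hom(Y\cdot Z',Z\cdot Y')/\mathcal I .
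\]

It suffices to show that $\mathcal I$, $\mathcal I'$ and the cone of this map are acyclic. Filtering by weight, we may replace the four factorizations by their weight zero parts, and then $Y$ and $Z'$ by single components. All the complexes now split as direct sums according to $\wt_a$.

If the component of $Z'$ has a black strand to the left of the first blue strand of $Y'$, all the complexes are acyclic by Lemma~\ref{lem:sep}. Otherwise, the same lemma says that concatenation is a quasi-isomorphism to the whole complex. Its image has $\wt_a=0$, so the part with $\wt_a\ne0$ is acyclic.
\end{proof}

Form the connected sum $\beta\#\beta'$ by placing two plats side by side and letting them share the free strand. In Lemma~\ref{lem:glue}, take $Y$ to be the ovals on the caps of $\beta$, and $Y'$ the ovals on the cups of $\beta'$. Take $Z=\bB_\beta\bX$ and $Z'=\bB_{\beta'}^{-1}\bX$. We obtain
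\begin{equation}\label{eq:kunneth}
H(C(\beta\#\beta'))\cong H(C(\beta))\otimes H(C(\beta')).
\end{equation}

The \emph{zigzag} is the long unknot with one cup, one cap and no crossings.

\begin{lem}\label{lem:zigzag}
The homology of the zigzag is $\bV$.
\end{lem}

\begin{proof}
Call its strands $a,b,c$; their signs are $+,-,+$. By Lemma~\ref{lem:sep}, only one component of the source contributes to $H(X\cdot c,\,a\cdot X)$, and we get $H(b\cdot\Theta\cdot c,X)$.

Here a diagram ending in $N_\mu$ has $\wt_b=\mu$ and $\wt_c=0$. So the terms of the differential of $X$ which cross blue strands act by zero. The strands of label $\mu$ cross $b$, and the remaining strands cross $c$. The homology is therefore
\[
\textstyle\bigoplus_\mu q^{M\hgt\gamma}x^{\gamma/2-\mu}\int\Ind N_\mu .
\]
By \eqref{eq:Emu}, Proposition~\ref{prop:end} and Lemma~\ref{lem:strata}(3), this is $q^{M\hgt\gamma}\bV$.
\end{proof}

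\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (3)]
Consider $P(H(C(\beta)))/P(\bV)^m$. By Propositions \ref{prop:braid} and \ref{prop:moves}, it is unchanged by the moves (i) of Proposition~\ref{prop:plats}. At the cap end we use $H(\bX,\bB_gY)\cong H(\bB_g^{-1}\bX,Y)$. By \eqref{eq:kunneth} and Lemma~\ref{lem:zigzag}, it is unchanged by the move (ii). So it is a knot invariant $\mathcal P(K)$, and we put $H^{(m)}(K)=H(C(\beta))$. This proves (1), and (3) is \eqref{eq:kunneth}.
\end{proof}

\subsection{Categorification theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Specialize $q=\zeta$ and $x^\mu=\zeta^{2(\lambda,\mu)}$ in the split Grothendieck group of $\cT$. By \cite{KL}, the result is $(U^-_\zeta)^{\otimes(n+1)}$, and the words span $\mathfrak u^{\otimes(n+1)}$. The class $[Y]$ of the module underlying a factorization is a homotopy invariant, since $\zeta^r=-1$.

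Put $V_a=V(\epsilon_a\lambda)$, with highest weight vector $v_a$. Define
\[
\pi\colon\mathfrak u^{\otimes(n+1)}\to V_1\otimes\dots\otimes V_n,\qquad 1\otimes f_1\otimes\dots\otimes f_n\mapsto f_n(\cdots f_2(f_1v_1\otimes v_2)\cdots\otimes v_n),
\]
and let $\pi$ kill words with a strand in region $0$. Here a black word $U=i_1\cdots i_k$ stands for $F_U=F_{i_k}\cdots F_{i_1}$.

\emph{Crossings.} Compare the cone defining $\sF_L$ with the coproduct \eqref{eq:coprod}. By induction on $U$, we get
\begin{equation}\label{eq:piS}
\pi[Y\cdot\bS_A(U)]=\pi[Y]\otimes F_Uv_A,
\end{equation}
where $v_A$ is the tensor product of the highest weight vectors in the block $A$. The classes of the objects in \eqref{eq:Bstd} span $\mathfrak u^{\otimes(n+1)}$. Comparing \eqref{eq:Bstd} with \eqref{eq:R}, we see that $\pi$ intertwines $\bB_s$ with the inverse braiding, up to a nonzero scalar that depends only on the two signs.

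\emph{Cups.} Let $U$ be a black word of label $\gamma$. Its thin object is $G_U\otimes\Theta$ for a graded space $G_U$, and its class is a fixed nonzero multiple of $F_U$. Some $F_U$ is nonzero. Hence $[\Theta]$ is a nonzero multiple of $F_{\rm top}$, and $\chi(G_U)$ is proportional to $F_U/F_{\rm top}$. By \eqref{eq:piS} and Lemma~\ref{lem:cup}, $\pi[\bX]$ is a nonzero multiple of $m$ coevaluations tensored with $v_n$.

\emph{Caps.} We claim that $\chi\Hom(\bX,Y)$ is a linear function of $[Y]$. Passing to weight zero parts does not change $\chi$. Choose $U$ with $\chi(G_U)\ne0$. Then $G_U\otimes N$ is an iterated cone of thin words. So it suffices to treat $\chi\Hom(Z,Y)$ with $Z$ thin.

This complex is finitely generated over the polynomial ring of dots on $Z$, and its differential is linear over that ring. Its Hilbert series differs from that of its homology by $1+q^{-r}$ times the Hilbert series of the boundaries. None of these series has a pole at $q=\zeta$. So $\chi\Hom(Z,Y)$ is the value at $\zeta$ of the Hilbert series of the complex, and the claim follows.

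We evaluate this function on a thin word, using the flip of \eqref{eq:mackey}. An oval is closed on both sides, so by \eqref{eq:coind} and its mirror it has no nonzero maps to a thin word with a strand outside its block. Hence the function vanishes unless the word consists of black words $U_1,\dots,U_m$ of label $\gamma$, one inside each cap. In that case its value is a constant times $\prod_kF_{U_k}/F_{\rm top}$.

Now compose $\pi$ with the $m$ evaluation maps and the coefficient of $v_n$. This functional has the same description, with a nonzero constant, because the evaluation maps are module maps. So the two functionals are proportional.

\emph{Normalization.} We have shown that
\[
\mathcal P(K)|_{q=\zeta}=\kappa\prod u_{\epsilon\epsilon'}^{\pm1}\cdot J(K;x).
\]
The product runs over the crossings, and $u_{\epsilon\epsilon'}\ne0$ depends only on the signs of the two strands; it includes the framing correction. The constant $\kappa$ depends only on the signs at the two ends of the braid.

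For a plat of the unknot, both $\mathcal P$ and $J$ equal $1$. Multiplying such plats by $\sigma_1^2$ and by $h$ shows that $u_{+-}u_{-+}=u_{++}^2=u_{--}^2=1$. So $\kappa\prod u^{\pm1}_{\epsilon\epsilon'}$ is unchanged by crossing changes. Every long plat can be unknotted by crossing changes, so this factor is $1$.
\end{proof}

\appendix

\section{Long plats}

We derive the version of Birman's theorem used above. Put
\[
s_k=\sigma_{2k}\sigma_{2k-1}\sigma_{2k+1}\sigma_{2k},\qquad h_k=\sigma_{2k}\sigma_{2k-1}^2\sigma_{2k}.
\]

\begin{prop}\label{prop:plats}
A function $f$ of long plats is an invariant of oriented knots if it is unchanged by:
\begin{enumerate}
\item[(i)] multiplying the braid on either side by $\sigma_{2k-1}$ or $h_k$ for $k\le m$, or by $s_k$ for $k<m$;
\item[(ii)] taking the connected sum with the zigzag.
\end{enumerate}
\end{prop}

\begin{proof}
Adding the point at infinity turns a long plat into a bridge position with $m+1$ bridges. One of the $2m+2$ punctures of the bridge sphere is marked $\infty$. Let $G$ be the group of braids whose mapping class on the sphere extends over the trivial tangle. Equivalent marked positions come from braids that differ on both sides by elements of $G$.

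We first show that the braids in (i) generate $G$. The group they generate contains the full twist, so we may work on the sphere. Join the punctures in pairs by the standard arcs $c_1,\dots,c_{m+1}$, the last one going from the free puncture to $\infty$. Let $\Gamma$ be the group of mapping classes which preserve the union of these arcs. By Hilden's theorem \cite{Hi}, the classes that extend over the tangle are generated by $\Gamma$ and $h_1$.

A $\Gamma$-conjugate of $h_1$ pushes an endpoint of one arc around another arc, along a simple loop that otherwise avoids the arcs. These pushes fix all the punctures. So $G$ is generated by the pushes and by the stabilizer $\Gamma_\infty$ of $\infty$. The latter is generated by the $\sigma_{2k-1}$ and the $s_k$. There are three kinds of pushes.
\begin{itemize}
\item A push of a finite puncture around $c_k$, with $k\le m$, is $\Gamma_\infty$-conjugate to $h_1^{\pm1}$ or $h_m^{\pm1}$.
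\item A push of $\infty$ around $c_k$, multiplied by a parallel push of the free puncture, lies in $\Gamma_\infty$ by the lantern relation.
\item On the sphere, a push around $c_{m+1}$ is a product of pushes around the other arcs and of a full twist of the arc containing the moving puncture.
\end{itemize}
This proves the claim, so $f$ is a function of marked bridge positions.

A perturbation adds a cancelling maximum and minimum near a puncture. By (ii), $f$ is unchanged by the perturbation at a puncture next to $\infty$. The perturbations at the two ends of a bridge are equivalent, by sliding the new bridge along the old one. This equivalence respects the cyclic order of the punctures and fixes those not involved. So each bridge position $\mathfrak b$ has a well-defined perturbation $\mathfrak b^+$.

Sliding the perturbation once around the knot gives a self-equivalence of $\mathfrak b^+$ which moves every puncture two steps along the knot. Since the orientation at $\infty$ is prescribed, all admissible markings of $\mathfrak b^+$ are equivalent. Hence $f(\mathfrak b,\infty)=f(\mathfrak b^+)$ is independent of the marking and unchanged by perturbation.

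Finally, any two bridge positions of an oriented knot become equivalent after perturbations. This is Birman's theorem \cite{Bir}, in the oriented form stated in \cite[Section 5]{Big}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ADO} Y. Akutsu, T. Deguchi and T. Ohtsuki, Invariants of colored links, \emph{J. Knot Theory Ramifications} 1 (1992).

\bibitem{Be} A. Beliakova, A simplification of combinatorial link Floer homology, \emph{J. Knot Theory Ramifications} 19 (2010).

\bibitem{Big} S. Bigelow, A homological definition of the Jones polynomial, \emph{Geom. Topol. Monogr.} 4 (2002).

\bibitem{Bir} J. Birman, On the stable equivalence of plat representations of knots and links, \emph{Canad. J. Math.} 28 (1976).

\bibitem{BKM} J. Brundan, A. Kleshchev and P. McNamara, Homological properties of finite-type Khovanov--Lauda--Rouquier algebras, \emph{Duke Math. J.} 163 (2014).

\bibitem{CGP} F. Costantino, N. Geer and B. Patureau-Mirand, Some remarks on the unrolled quantum group of $\mathfrak{sl}(2)$, arXiv:1406.0410.

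\bibitem{DN} B. Dupont and G. Naisse, Categorification of infinite-dimensional $\mathfrak{sl}_2$-modules and braid group 2-actions I: tensor products, arXiv:2103.14760.

\bibitem{Dy} T. Dyckerhoff, Compact generators in categories of matrix factorizations, \emph{Duke Math. J.} 159 (2011).

\bibitem{EP} A. Efimov and L. Positselski, Coherent analogues of matrix factorizations and relative singularity categories, \emph{Algebra Number Theory} 9 (2015).

\bibitem{GP} N. Geer and B. Patureau-Mirand, The trace on projective representations of quantum groups, \emph{Lett. Math. Phys.} 108 (2018).

\bibitem{Gu} P. Guicardi, On diagrammatic categorification of Verma modules I: braiding, arXiv:2609.10941.

\bibitem{Ha} M. Harper, A non-abelian generalization of the Alexander polynomial from quantum $\mathfrak{sl}_3$, arXiv:2008.06983.

\bibitem{Hi} H. Hilden, Generators for two groups related to the braid group, \emph{Pacific J. Math.} 59 (1975).

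\bibitem{It} T. Ito, A homological representation formula of colored Alexander invariants, \emph{Adv. Math.} 289 (2016).

\bibitem{Ka} S. Kato, Poincar\'e--Birkhoff--Witt bases and Khovanov--Lauda--Rouquier algebras, \emph{Duke Math. J.} 163 (2014).

\bibitem{Ke} B. Keller, On differential graded categories, \emph{Proceedings of the ICM} (2006).

\bibitem{KL} M. Khovanov and A. Lauda, A diagrammatic approach to categorification of quantum groups I, \emph{Represent. Theory} 13 (2009).

\bibitem{KQ} M. Khovanov and Y. Qi, An approach to categorification of some small quantum groups, arXiv:1208.0616.

\bibitem{KR} M. Khovanov and L. Rozansky, Matrix factorizations and link homology, \emph{Fund. Math.} 199 (2008).

\bibitem{KLo} A. Kleshchev and J. Loubert, Affine cellularity of Khovanov--Lauda--Rouquier algebras of finite types, \emph{Int. Math. Res. Not.} (2015).

\bibitem{LNV} A. Lacabanne, G. Naisse and P. Vaz, Tensor product categorifications, Verma modules and the blob 2-category, \emph{Quantum Topol.} 12 (2021).

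\bibitem{LV} A. Lauda and M. Vazirani, Crystals from categorified quantum groups, \emph{Adv. Math.} 228 (2011).

\bibitem{MOS} C. Manolescu, P. Ozsv\'ath and S. Sarkar, A combinatorial description of knot Floer homology, \emph{Ann. of Math.} 169 (2009).

\bibitem{NV} G. Naisse and P. Vaz, 2-Verma modules, \emph{J. Reine Angew. Math.} 782 (2022).

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, Holomorphic disks and knot invariants, \emph{Adv. Math.} 186 (2004).

\bibitem{QRSW} Y. Qi, L.-H. Robert, J. Sussan and E. Wagner, Colored Khovanov homology theories at prime roots of unity, arXiv:2610.01122.

\bibitem{Ra} D. Radford, The trace function and Hopf algebras, \emph{J. Algebra} 163 (1994).

\bibitem{Ras} J. Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University (2003).

\bibitem{RV} E. Rizzo and P. Vaz, Enhanced nilHecke algebras and baby Verma modules, arXiv:2308.01950.

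\bibitem{Ro} R. Rouquier, 2-Kac--Moody algebras, arXiv:0812.5023.

\bibitem{Ru} M. Rupert, Categories of weight modules for unrolled restricted quantum groups at roots of unity, \emph{J. Algebra Appl.} 21 (2022).

\bibitem{We} B. Webster, Knot invariants and higher representation theory, \emph{Mem. Amer. Math. Soc.} 250 (2017).

\bibitem{Wu} H. Wu, A colored $\mathfrak{sl}(N)$ homology for links in $S^3$, \emph{Dissertationes Math.} 499 (2014).

\end{thebibliography}

\end{document}
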